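\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,body={15cm,23cm}]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorema}{Theorem A}
\newtheorem*{corollaryb}{Corollary B}
\newtheorem*{hypothesis}{Hypothesis}
\newtheorem*{result}{Result}

\newcommand{\spaceP}{\mathcal{P}}
\newcommand{\spaceQ}{\mathcal{Q}}
\newcommand{\linel}{\mathfrak{L}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Projective Planes with Many Automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the order of a group of automorphisms is enough, by itself, to force a finite projective plane to be Desarguesian. For each $\varepsilon>0$ and all large $x$, if a plane of order $x$ admits a group of order at least $x^{15/2+\varepsilon}$ then the plane is Desarguesian and the group contains $PSL(3,x)$. In particular every plane of order $x$ has $O(x^8\log x)$ automorphisms, and this bound is best possible.
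\end{abstract}

\section{Background definitions and main results}

Let $\spaceP$ be a finite projective plane of order $x$. A central question about such planes is how much symmetry forces $\spaceP$ to be Desarguesian. Ostrom and Wagner \cite{ow} showed that a group which is $2$-transitive on points is enough, and it is conjectured that a transitive group is enough. Kantor \cite{kantor} dealt with primitive groups, apart from regular and Frobenius groups of prime degree. Gill proved that a transitive group on a non-Desarguesian plane has no {\it components}, that is, no subnormal quasi-simple subgroups \cite{gill}. He later showed that $A_5$ is its only possible non-abelian composition factor \cite{gill2}. Other work concerns large quasiregular groups \cite{dp,lowschmidt}, or groups of a prescribed isomorphism type (see \cite{bm} and its references).

All of these results assume something about the action or the structure of the group. We will assume only that its order is large.

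The Desarguesian plane of order $x=p^a$ has about $ax^8$ automorphisms. For an arbitrary plane the best bound known to us is $x^{O(\log\log x)}$. It follows from Miller's observation \cite{miller} that a plane is generated by $O(\log\log x)$ points; see \cite{babai} for a survey of related questions. Polynomial bounds were known for abelian groups \cite[Chapter XIII]{hp} and for single automorphisms of Steiner systems \cite{bs}, but apparently not for $\Aut\spaceP$. Our main theorem gives the correct bound, and shows that only the Desarguesian planes come near it.

\begin{theorema}
For every $\varepsilon>0$ there is an $x_0$ with the following property. Let $G$ be a group of automorphisms of a projective plane $\spaceP$ of order $x\geq x_0$, and suppose that
$$|G|\geq x^{15/2+\varepsilon}.$$
Then $\spaceP$ is Desarguesian and $G\geq PSL(3,x)$.
\end{theorema}

Since $\spaceP$ has $(1+o(1))x^8$ ordered quadrangles, we obtain:

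\begin{corollaryb}
Let $\spaceP$ be a projective plane of order $x$.
\begin{itemize}
\item If $x$ is large then $|\Aut\spaceP|\leq x^8\log_2x$.
\item If $\spaceP$ is non-Desarguesian then $|\Aut\spaceP|\leq x^{15/2+o(1)}$, and $\Aut\spaceP$ has at least $x^{1/2-o(1)}$ orbits on quadrangles.
\end{itemize}
In particular, for every large prime power $x$, the Desarguesian plane has more automorphisms than any other plane of order $x$.
\end{corollaryb}

Theorem A is a finite counterpart of the theorems of Salzmann and others which recognize the classical compact planes by the dimension of their automorphism groups \cite{salzmann}. It does not settle the conjecture on transitive planes, since a transitive group may have order as small as $x^2+x+1$.

We do not expect the exponent $15/2$ to be optimal. The stabilizer of a line in $PGL(3,x)$ shows that it cannot be reduced below $6$ in Theorem A. The L\"uneburg planes \cite{luneburg} show that it cannot be reduced below $5$ in Corollary B.

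Our proof uses the Classification of Finite Simple Groups.

\section{Overview of Proof}

For a group $K$ of permutations of a finite set $X$, write $f(K)=|\Fix K|$. We call a group $A\leq\Sym(X)$ {\it sparse} if, whenever $K^*\leq K\leq A$,
$$f(K^*)=f(K)\quad\text{or}\quad f(K^*)\geq f(K)^2.$$
Bruck's bound on the order of a subplane implies that the stabilizer in $\Aut\spaceP$ of a line and two points off it has a faithful sparse action of degree $x$. Our framework is the following theorem.

\begin{theorem}\label{t:sparse}
A sparse group of degree at most $x$ has order at most $x^{16/3+o(1)}$.
\end{theorem}

In Miller's argument one stabilizes points one at a time and loses a factor of $x$ at each step. We look instead for orbits which are no longer than the current fixed set. The fixed set squares in size at each step, so the losses at all such steps telescope to a single factor of $x$. Short orbits of this kind are provided by $p$-groups, and the Classification lets us control the rest of the group by its $p$-subgroups. This is done in Section \ref{s:framework}.

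Theorem \ref{t:sparse} already gives a polynomial bound for $|\Aut\spaceP|$. In Section \ref{s:basic} we apply it to planes and fix a hypothesis. We then divide the analysis according to the components of $G$, as in \cite{gill}. Sections \ref{s:abelian} and \ref{s:components} show that $G$ is almost simple, and Sections \ref{s:small} to \ref{s:lie} identify its socle.

\section{Framework results}\label{s:framework}

Let $x$ be large and put $k=2+\log_2\log_2x$. The symbol $\Lambda$ stands for a quantity bounded by $\exp((\log\log x)^{O(1)})$, with an absolute implied constant; it need not be the same at each occurrence. Note that $\Lambda^k$ is again of this form and that $\Lambda\leq x^{o(1)}$.

\subsection{Simple groups and linear groups}

Let $T$ be a simple group of Lie type in characteristic $p$, whose untwisted root system has rank $l$ and $\nu$ positive roots. Define $q$ by $|T|_p=q^\nu$ and put $\dim T=2\nu+l$. We set aside finitely many small simple groups and count them as sporadic. Then we have the following standard facts; see \cite[Chapter 5]{kl}, and \cite{ls} for (L3).
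\begin{itemize}
\item[(L1)] $|T|\leq q^{\dim T}=O(l|T|)$ and $|\Out T|=O(\log|T|)$.
\item[(L2)] Every quasi-simple cover of $T$ has an abelian $p'$-subgroup whose image $\overline S$ in $T$ satisfies $|T|\leq|T|_p^2|\overline S|$.
\item[(L3)] If $T$ has a non-trivial projective representation of degree $r$ in characteristic other than $p$, then $q^l=O(r)$. Hence $|T|\leq r^{O(\log r)}$, and every proper subgroup of $T$ has order $O(|T|_p^2)$.
\item[(L4)] If $T$ is not of type $A_1$, $A_2$ or ${}^2A_2$, then $|T|\leq|T|_p^{5/2}$ and every non-trivial projective representation of $T$ in characteristic $p$ has degree at least $4$.
\end{itemize}
To see (L2), note that the cover is a quotient of the simply connected group, which has order at most $q^{\dim T}$. The maximal tori of that group have orders $\det(q-w\phi)$, where $w$ runs over the Weyl group and $\phi$ is the twist \cite[\S3.3]{carter}. The Weyl group has no non-zero invariants in the positive exterior powers of its reflection representation. So the mean of these orders is $q^l$, and we take a torus of at least this order.

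The next lemma rests on the familiar analysis of primitive linear groups; compare \cite{bcp}.

\begin{lemma}\label{l:linear}
Let $H$ act linearly on a non-zero $GF(p)$-space $V$ with $|V|\leq x^3$. Then there are a subgroup $H_1\geq C_H(V)$ of index at most $\Lambda$ in $H$, a non-zero $H_1$-submodule $W$, and a $p$-subgroup $U$ of the group $J$ induced by $H_1$ on $W$, such that
\begin{enumerate}
\item[(a)] $|J|\leq\Lambda|U|^2|W|$;
\item[(b)] either $U$ has class at most $2$, or $|J|\leq\Lambda|U|^{5/2}|W|^{1/4}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\lambda=(\log_2x)^{10}$. Suppose that a subgroup of index at most $\lambda$, containing the kernel of the action, preserves a non-zero subspace of at most half the dimension. Then we pass to that subgroup and that subspace. We also pass to an irreducible submodule whenever the module is reducible. The first operation occurs at most $\log_2\dim V$ times. We arrive at $H_1$ of index at most $\Lambda$ and an irreducible module $W$, of dimension $r\leq3\log_2x$, such that
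\begin{itemize}
\item[$(*)$] no subgroup of index at most $\lambda$ in $J$ preserves a non-zero subspace of dimension at most $r/2$.
\end{itemize}
In particular $J$ is primitive, so its normal subgroups act homogeneously.

Let $Z$ be a maximal abelian normal subgroup of $J$ and put $J_0=C_J(Z)$. Then $Z$ spans a field, so $Z$ is cyclic and $|J:J_0|\leq r$. The Fitting subgroup $F$ of $J_0$ is a $p'$-group with centre $Z$. Its characteristic abelian subgroups all lie in $Z$, so it has class at most $2$. Hence $|F:Z|$ is the square of the degree of a faithful absolutely irreducible representation of $F$, and $|F:Z|\leq r^2$. Therefore
$$|J_0:C_{J_0}(F)|\leq|\Aut(F/Z)|\,|\Hom(F/Z,Z)|\leq\Lambda.$$
Let $L_1,\dots,L_s$ be the components of $J_0$, let $E$ be their product and put $T_i=L_i/Z(L_i)$. An absolutely irreducible constituent of $E$ on $W$ is faithful, so it is a tensor product of $s$ non-trivial factors. Thus $s\leq\log_2r$. Since $C_{J_0}(FE)=Z$, (L1) gives
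$$|J|\leq\Lambda|Z||T_1|\cdots|T_s|.$$

Suppose that some $T_i$ is alternating of degree $t\geq9$. Then $t\leq r+2$ by \cite[Proposition 5.3.7]{kl}. Let $y_1,y_2\in L_i$ be elements of order $3$ which lift disjoint $3$-cycles. Their common centralizer in $J$ has index at most $s^2t^6\leq\lambda$. The group $\langle y_1,y_2\rangle$ is abelian and not cyclic, so it contains some $y\neq1$ which fixes a non-zero vector. Either the kernel or the image of $y-1$ now contradicts $(*)$.

By (L3), those $T_i$ which are sporadic, or of Lie type in characteristic other than $p$, contribute a factor of at most $\Lambda$. We discard them. In each remaining $L_i$ take a Sylow $p$-subgroup $U_i$ and a subgroup $S_i$ as in (L2). Put $U=\prod U_i$ and $S=Z\prod S_i$, so that $|J|\leq\Lambda|U|^2|S|$. Now $S$ is an abelian $p'$-group. The dimension of the $GF(p)$-algebra which it spans is the number of its weights on $W\otimes\overline{GF(p)}$. Thus $|S|\leq|W|$, and (a) follows.

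If every remaining $T_i$ has type $A_1$, $A_2$ or ${}^2A_2$ then $U$ has class at most $2$. Otherwise we may suppose that (L4) applies to $T_1$. The group $S^*=Z\prod_{i>1}S_i$ centralizes $L_1$, and $L_1$ fixes no non-zero vector. So every weight space of $S^*$ has dimension at least $4$, and $|S^*|\leq|W|^{1/4}$. Since $|J|\leq\Lambda|U|^{5/2}|S^*|$, we have (b).
\end{proof}

\subsection{Sparse groups}

From now on $|X|\leq x$, and $K_{(Y)}$ denotes the point-wise stabilizer of $Y$ in $K$. Subgroups of a sparse group are sparse, and so is the group induced on the fixed set of a normal subgroup. Along a descending chain of subgroups of a sparse group, $f$ increases at most $k$ times. In particular a sparse group has order at most $x^k$.

\begin{lemma}\label{l:descent}
Let $K$ be sparse and let $Y$ be a union of $K$-orbits of length at most $b$. Then there is an integer $j\geq0$ with $|K:K_{(Y)}|\leq b^j$ and $f(K)^{2^j}\leq f(K_{(Y)})$.
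\end{lemma}
\begin{proof}
Repeatedly stabilize a point of $Y$ which is not yet fixed. Each step has index at most $b$. It increases $f$, and so at least squares $f$.
\end{proof}

\begin{lemma}\label{l:subnormal}
Let $K\leq B_0\leq B\leq\Sym(X)$, with $K$ sparse and $B_0$ subnormal in $B$. Let $\Delta$ be a non-empty $B_0$-invariant subset of $\Fix K$ and put $Y=\bigcup_{g\in B}\Delta^g$. Then $|K:K_{(Y)}|\leq f(K_{(Y)})/f(K)$.
\end{lemma}
\begin{proof}
Suppose first that $B_0\unlhd B$. Then $K$ stabilizes every $\Delta^g$, so its orbits on $Y$ have length at most $m=f(K)$. Lemma \ref{l:descent} gives
$$|K:K_{(Y)}|\leq m^j\leq m^{2^j-1}\leq f(K_{(Y)})/m.$$
In general we apply this along a subnormal series, replacing $K$ and $\Delta$ by $K_{(Y)}$ and $Y$ at each step.
\end{proof}

\begin{lemma}\label{l:pgroup}
A sparse $p$-group $P$ of degree $d$ has order at most $d^2$. If $P$ has class at most $2$ then $|P|\leq d^{3/2}$.
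\end{lemma}
\begin{proof}
We use induction on $d$. Suppose that $P$ has no faithful orbit. By splitting a minimal faithful union of orbits in two, we find invariant sets whose kernels $N_1,N_2$ are non-trivial and intersect trivially. Each $P/N_i$ is sparse on $\Fix N_i$, a set of size at most $\sqrt d$. The result follows because $P$ embeds in $P/N_1\times P/N_2$.

Now let $\alpha^P$ be a faithful orbit. Lemma \ref{l:subnormal}, with $K=B_0=P_\alpha$ and $\Delta=\{\alpha\}$, gives $|P_\alpha|\leq d$. If $P$ has class at most $2$ then $P_\alpha Z(P)\unlhd P$. In that case the orbits of $P_\alpha$ on $\alpha^P$ have length at most $|\alpha^{Z(P)}|\leq f(P_\alpha)$. Since $2j\leq2^j$, Lemma \ref{l:descent} gives $|P_\alpha|\leq\sqrt d$.
\end{proof}

\begin{proposition}\label{p:step}
Let $K$ be sparse with $f(K)\geq1$, and let $R\leq\Sym(X)$ be normalized by $K$. If $R$ is abelian put $\gamma=10/3$. Otherwise suppose that $KR$ is sparse and put $\gamma=13/3$. Then there is a subgroup $K^*\leq K$ such that $\Fix K^*$ is $R$-invariant and
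\begin{equation}\label{e:step}
|K:K^*|\leq\Lambda\left(\frac{f(K^*)}{f(K)}\right)^\gamma.
\end{equation}
\end{proposition}
\begin{proof}
Write $\Phi=\Fix K$ and $m=|\Phi|$, and suppose that $R$ does not stabilize $\Phi$. It is enough to find a subgroup which satisfies (\ref{e:step}) and has more than $m$ fixed points, since this step can be repeated at most $k$ times.

For this purpose we may replace $K$ by any subgroup of index at most $\Lambda$: either its fixed set is still $\Phi$, or we have finished. We may also replace $R$ by any $K$-invariant subgroup which does not stabilize $\Phi$. So take $R$ minimal, and let $R_0$ be a maximal proper $K$-invariant normal subgroup of $R$. Then $R_0$ stabilizes $\Phi$ and $R/R_0$ is characteristically simple. We make one more reduction.
\begin{itemize}
\item Suppose that $R/R_0$ is an elementary abelian $p$-group. Choose $\beta\in\Phi$ with $\beta^R\not\subseteq\Phi$. By maximality of $R_0$, both $R_\beta R_0$ and the stabilizer of $\Phi$ in $R$ equal $R_0$. In particular $|R/R_0|\leq x$. We apply Lemma \ref{l:linear} to $K$ acting on $R/R_0$, and replace $K$ by $H_1$ and $R$ by the pre-image of $W$.
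\item Otherwise $R/R_0$ is a product of at most $k\log_2x$ non-abelian simple groups. The pre-image of one of them does not stabilize $\Phi$. We replace $R$ by this pre-image and $K$ by its normalizer in $K$.
\end{itemize}
In both cases every normal subgroup of $R$ which stabilizes $\Phi$ now lies in $R_0$.

Put $Y=\bigcup_{g\in R}\Phi^g$, $K^*=K_{(Y)}$, $n=f(K^*)$ and $C=C_K(R/R_0)$. Then $n\geq|Y|>m$. The group $[K^*,R]$ is normal in $R$ and fixes $Y$ point-wise, so $K^*\leq C$. Write $m=n^\mu$. Since $K^*\unlhd K$, we can apply Lemma \ref{l:descent} to the set $\Fix K^*$. It gives an integer $j\geq1$ such that $\mu\leq2^{-j}$ and
\begin{equation}\label{e:trivial}
|K:K^*|\leq n^j\leq(n/m)^{j/(1-2^{-j})}.
\end{equation}

{\bf Case: $R/R_0=W$ is abelian.} By (\ref{e:trivial}) we may assume that $j\geq2$, so $\mu\leq1/4$. Take $J=K/C$ and $U$ as in Lemma \ref{l:linear}, and let $K_1$ be the pre-image of $U$ in $K$. Since $U$ is unipotent on $W$, the group $K_1R_0$ is subnormal in $K_1R$. Lemma \ref{l:subnormal}, with $\Delta=\Phi$, gives $|U|\leq|K_1:K^*|\leq n/m$. Also $|W|\leq|\beta^R|\leq n$. Hence
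$$|K:K^*|\leq\frac{|J|}{|U|}\cdot\frac nm\leq\Lambda|U||W|\frac nm\leq\Lambda\frac{n^3}{m^2}\leq\Lambda(n/m)^{10/3}.$$

{\bf Case: $R/R_0=T$ is alternating or sporadic.} Since $|T|\leq x^k$, there is an $\Aut T$-invariant generating set of $T$ of size at most $\Lambda$: we take the $3$-cycles, or all of $T$. Choose $R_0g$ in this set with $\Phi^g\neq\Phi$. Its centralizer in $K$ has index at most $\Lambda$ and stabilizes $\Phi^g$, a set of size $m$. Now pass to the point-wise stabilizer of $\Phi^g$. This has more than $m$ fixed points, and it satisfies (\ref{e:step}) by the calculation in Lemma \ref{l:subnormal}.

{\bf Case: $R/R_0=T$ is of Lie type.} For $j\leq4$ the exponent in (\ref{e:trivial}) is at most $64/15<13/3$. So we may assume that $\mu\leq1/32$.

Let $N$ be the kernel of $KR$ on $Y$. Then $KR/N$ is sparse on $\Fix N$, a set of size at most $n$. It has $T$ as a section because $R\cap N\leq R_0$. Thus $|T|_p\leq n^2$ by Lemma \ref{l:pgroup}.

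Choose $\beta\in\Phi$ with $\beta^R\not\subseteq\Phi$. Then $S=R_\beta R_0/R_0$ is a proper subgroup of $T$, of index at most $n$, and it is normalized by $K/C\leq\Aut T$. If $S=1$ then $|T|\leq n$. If $S\neq1$ then $N_T(S)$ is proper, and so has order $O(n^4)$ by (L3). Either way $|K:C|\leq\Lambda n^4$.

Finally $C$ stabilizes every $\Phi^g$ with $g\in R$. By Lemma \ref{l:descent}, $|C:K^*|\leq m^i$ for some $i$ with $\mu\leq2^{-i}$. Now $i\mu\leq\mu\log_2(1/\mu)\leq5/32$, and so
$$|K:K^*|\leq\Lambda n^{133/32}\leq\Lambda(n/m)^{133/31}\leq\Lambda(n/m)^{13/3}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sparse}]
Let $A\neq1$ be sparse and put $a=\max(f(A),1)$. Choose a point $\alpha$ moved by $A$, so that $f(A_\alpha)\geq a^2$. Apply Proposition \ref{p:step} with $K=A_\alpha$ and $R=A$. The set $\Fix K^*$ contains $\alpha^A$, so $|A:A_\alpha|\leq f(K^*)$. Therefore
$$|A:K^*|\leq\Lambda\,(f(K^*)/a)^{16/3}\quad\text{and}\quad f(K^*)>f(A).$$
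We repeat this with $K^*$ in place of $A$. After at most $k$ steps we reach the trivial group, and multiplying the inequalities gives $|A|\leq\Lambda^kx^{16/3}$.
\end{proof}

\section{Basic Results and Notation}\label{s:basic}

From here on $\spaceP$ has order $x$ and $v=x^2+x+1$ points. We write $a\lesssim b$ to mean $a\leq bx^{o(1)}$.

\subsection{Projective Plane Results}

A group of automorphisms is {\it planar} if it fixes a quadrangle point-wise. Its fixed points and lines then form a subplane. We use the following standard facts and their duals; see \cite[Chapters III and IV]{hp} or \cite{dembowski}.
\begin{itemize}
\item[(P1)] A set of points containing no quadrangle lies on a line, apart from at most one point. Hence an orbit containing no quadrangle is collinear or is a triangle. Also, if a non-planar group fixes some point or line, then its normalizer has an orbit of length at most $3$ on the fixed points or on the fixed lines.
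\item[(P2)] (Bruck) A proper subplane has order at most $\sqrt x$. Hence a non-trivial automorphism fixes at most $x+\sqrt x+1$ points.
\item[(P3)] (Baer) An involution is either a perspectivity or planar.
\item[(P4)] A non-abelian simple group of perspectivities with a common centre has a common axis. Hence it is semiregular away from the centre and the axis, and has order at most $x$.
\end{itemize}
For (P4), recall that the elations in such a group form a normal subgroup. This subgroup is abelian if two elations have different axes, and is non-trivial if two homologies have different axes.

\begin{lemma}\label{l:collinear}
Let $x$ be large, and let $R$ be a non-planar group all of whose orbits on points are collinear. Then $R$ consists of perspectivities with a common centre.
\end{lemma}
\begin{proof}
Every point moved by $R$ lies on a fixed line, so by (P2) there are at least four fixed lines. By (P1), all but at most one of them pass through some fixed point $\beta$. Suppose that a line through $\beta$ is not fixed. Then its other $x$ points are all moved, and at most one of them lies on a fixed line. This is a contradiction.
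\end{proof}

We call a group $H$ {\it nearly planar} if either
\begin{enumerate}
\item[(i)] $H$ fixes a line and two points off that line; or
\item[(ii)] $H$ fixes the vertices of a triangle and is centralized by an automorphism which permutes them cyclically.
\end{enumerate}
A group which fixes the vertices of a triangle and a fourth point satisfies (i). In particular planar groups are nearly planar.

\begin{lemma}\label{l:nearly}
A nearly planar group $H$ has a faithful sparse action of degree $x$. Thus $|H|\lesssim x^{16/3}$.
\end{lemma}
\begin{proof}
In case (i), let $\linel$ be the line and let $\beta$ be its intersection with the line through the two points. In case (ii), let $\linel$ be a side and $\beta$ a vertex on it. Put $X=\linel\setminus\{\beta\}$. If $K\leq H$ fixes at least two points of $X$, then $K$ is planar and its fixed subplane has order $f(K)$. The result follows from (P2) and Theorem \ref{t:sparse}.
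\end{proof}

\begin{lemma}\label{l:pnearly}
Let $U$ be a $p$-group fixing a point $\alpha$, and let $z$ be an automorphism of order $p$ which centralizes $U$ and moves $\alpha$. Suppose that $p$ divides $v$, or that $\langle U,z\rangle$ fixes a line not through $\alpha$. Then $U$ is nearly planar.
\end{lemma}
\begin{proof}
In the second case (i) holds with the points $\alpha$ and $\alpha^z$. So suppose that $p$ divides $v$. Then $p$ is odd and $x+1\not\equiv0,1\pmod p$. Each fixed point of $U$ therefore lies on at least two fixed lines, and dually, so $U$ fixes the vertices of a triangle. If $U$ fixes a fourth point then (i) holds. If not, $z$ permutes the three vertices cyclically and (ii) holds.
\end{proof}

\begin{lemma}\label{l:sylow}
Let $U$ be a $p$-group of automorphisms of $\spaceP$ and let $z\in Z(U)$ have order $p$.
\begin{enumerate}
\item[(a)] For every $x$ we have $|U|\leq vx^2\leq2x^4$.
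\item[(b)] If $z$ fixes a point and is not a perspectivity, then $|U|\lesssim x^3$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) If $p$ does not divide $v$ then $U$ fixes a line. So we can always choose $\alpha$ such that Lemma \ref{l:pnearly} applies to $U_\alpha$. Then $|U_\alpha|\leq x^2$ by Lemmas \ref{l:pgroup} and \ref{l:nearly}.

(b) Suppose first that $U$ stabilizes a proper subplane, of order $m\leq\sqrt x$. By (a) the induced group has order at most $2m^4$. The kernel has order at most $x^2$ by Lemma \ref{l:pgroup}, and at most $x$ if $m>x^{1/4}$, by Lemma \ref{l:descent}. So $|U|\leq2x^3$ in this situation.

We may therefore assume that $z$ is not planar. By (P1) and duality, after passing to a subgroup of index at most $3$ which contains $z$, we may assume that $U$ fixes a line $\linel$. By Lemma \ref{l:collinear} some orbit $\alpha^{\langle z\rangle}$ is not collinear. Either it contains a quadrangle, or it is a triangle whose sides form a quadrilateral with $\linel$. In both cases $U_\alpha$ is planar.

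Now let $K\leq U$ be planar, with fixed subplane $\spaceQ$ of order $m$, and suppose that the stabilizer $U_\spaceQ$ is proper in $U$. Take $g\in N_U(U_\spaceQ)\setminus U_\spaceQ$. Then $K$ stabilizes $\spaceQ^g$ and acts non-trivially on it, and $\linel$ is a line of $\spaceQ^g$. Either $K$ moves a point of $\spaceQ^g$ on $\linel$, or it fixes all such points and moves a line of $\spaceQ^g$ through one of them. The stabilizer in $K$ of the moved point or line fixes a subplane of order $n\geq m^2$, and has index at most $m+1\leq2n/m$.

Starting from $U_\alpha$ and repeating this step, we reach a subgroup of index at most $2^kx$ in $U_\alpha$ whose fixed subplane is $U$-invariant. If that subplane is proper then the first paragraph applies. Otherwise the subgroup is trivial and $|U|\leq2^kxv$.
\end{proof}

\subsection{Hypothesis}\label{s:hypothesis}

Lemma \ref{l:nearly} gives $|\Aut\spaceP|\lesssim v^3x^{16/3}$. So we may define $\rho$ to be the infimum of those $t\geq1$ for which $|\Aut\spaceP|=O(x^{8t})$ holds for all finite planes. Then every plane $\spaceQ$ of order $m\leq x$ satisfies
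\begin{equation}\label{e:rho}
|\Aut\spaceQ|\lesssim m^{8\rho}.
\end{equation}

\begin{hypothesis}
The number $\varepsilon>0$ is fixed, $x$ is large, and $G$ is a subgroup of $\Aut\spaceP$ with $|G|\geq x^{15\rho/2+\varepsilon}$.
\end{hypothesis}

Formally we consider a sequence of such pairs $(\spaceP,G)$ with $x\to\infty$, and pass freely to subsequences. The hypothesis is self-dual. It also passes, with a smaller $\varepsilon$, to subgroups of index $x^{o(1)}$. The remaining sections establish:

\begin{result}
Under our hypothesis $\spaceP$ is Desarguesian and $G\geq PSL(3,x)$.
\end{result}

Since $|P\Gamma L(3,x)|\leq x^8\log_2x$, this result gives $\rho\leq\max(1,15\rho/16)$. Hence $\rho=1$, and Theorem A follows.

We call a subgroup $H$ of $G$ {\it large} if $|G:H|\lesssim x^2$. Point-stabilizers are large, and so are their subgroups of index $x^{o(1)}$.

\begin{lemma}\label{l:large}
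Assume the hypothesis and let $H$ be large. Then $|H|\geq x^{11\rho/2+\varepsilon/2}$. Furthermore $H$ has no nearly planar subgroup of index at most $x^{1/6}$, and $H$ normalizes no non-trivial planar group.
\end{lemma}
\begin{proof}
The first statement is clear, and the second follows from Lemma \ref{l:nearly}. If the third fails then $H$ stabilizes a proper subplane, of order $m$ say. Let $j\geq1$ be the largest integer with $m^{2^j}\leq x$. We bound the induced group by (\ref{e:rho}), and the kernel by Lemmas \ref{l:descent} and \ref{l:nearly}. This gives
$$|H|\lesssim x^{\rho e_j},\quad\text{where}\quad e_j=8/2^j+\min(j,16/3).$$
The values of $e_1,\dots,e_5$ are $5,4,4,9/2,21/4$, and $e_j\leq1/8+16/3$ for $j\geq6$. All are less than $11/2$, a contradiction.
\end{proof}

\section{$G$ has an abelian normal subgroup}\label{s:abelian}

The aim of this section is the following proposition.

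\begin{proposition}\label{p:abelian}
Under the hypothesis, $G$ has no non-trivial abelian normal subgroup.
\end{proposition}

Suppose that $N\neq1$ is an elementary abelian normal $p$-subgroup of $G$. By Lemma \ref{l:large}, $N$ is not planar. We choose a point $\alpha$ according to which of two situations occurs.
\begin{enumerate}
\item[(I)] $N$ fixes a point or a line. By (P1) and duality, after passing to a subgroup of index at most $3$ which contains $N$, we may assume that $G$ fixes a line $\linel$. Let $\alpha$ be a point off $\linel$ which is moved by $N$.
\item[(II)] $N$ fixes no point and no line. Then $p$ divides $v$ and no $N$-orbit is collinear. We claim that we can choose $\alpha$ with $N_\alpha=1$. If some orbit $\alpha^N$ contains a quadrangle then $N_\alpha$ is planar and normal in $G_\alpha$, so it is trivial by Lemma \ref{l:large}. Otherwise every orbit is a triangle and $p=3$. By (P2) a subgroup of order $9$ would have a regular orbit. Thus $|N|=3$ and any $\alpha$ will do.
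\end{enumerate}

Apply Lemma \ref{l:linear} to $G_\alpha$ acting on $N/N_\alpha$. We obtain a large subgroup $H_1\geq N_\alpha$ and a submodule $W=N_1/N_\alpha$. Put $\Delta=\alpha^{N_1}$. The actions of $H_1$ on $W$ and on $\Delta$ are equivalent.

\subsection{Case: $\Delta$ contains a quadrangle}

The kernel of $H_1$ on $W$ is planar, so it is trivial by Lemma \ref{l:large}. Thus $N_\alpha=1$ and we may identify $H_1$ with $J$. The $p$-group $U\leq H_1$ centralizes a non-trivial element $z$ of $N_1$. In both (I) and (II), Lemma \ref{l:pnearly} shows that $U$ is nearly planar, and so Lemma \ref{l:pgroup} applies to $U$.

Now $|W|\leq v$. If $U$ has class at most $2$ then $|H_1|\lesssim|U|^2v\lesssim x^5$. Otherwise $|H_1|\lesssim|U|^{5/2}v^{1/4}\lesssim x^{11/2}$. Both contradict Lemma \ref{l:large}.

\subsection{Case: $\Delta$ contains no quadrangle and (I) holds}

The stabilizer in $H_1$ of a second point of $\Delta$ is nearly planar. So Lemma \ref{l:large} gives $|\Delta|>x^{1/6}$, and $\Delta$ lies on a line $\linel_1$. The group $N_1H_1$ fixes $\linel_1$ and the point $\beta=\linel\cap\linel_1$.

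Let $H_2$ be the stabilizer in $H_1$ of two points of $\linel\setminus\{\beta\}$. As in Lemma \ref{l:nearly}, $H_2$ is faithful and sparse on $X=\linel_1\setminus\{\beta\}$. Apply Proposition \ref{p:step} to $H_2$ and the abelian group induced on $X$ by $N_1$. We obtain $H_3\leq H_2$ such that
$$m:=f(H_3)\geq|\Delta|>x^{1/6}\quad\text{and}\quad|H_2:H_3|\lesssim m^{10/3}.$$
By Lemma \ref{l:descent}, $|H_3|\leq x^j$ where $m^{2^j}\leq x$. Thus $j\leq2$, and for each such $j$ we have $m^{10/3}x^j\leq x^{10/3}$. Hence $|H_1|\leq x^2|H_2|\lesssim x^{16/3}$, which contradicts Lemma \ref{l:large}.

\subsection{Case: $\Delta$ contains no quadrangle and (II) holds}

If $\Delta$ is a triangle then $|N_1|=3$. So $C_{H_1}(N_1)$ is nearly planar and has index at most $2$ in $H_1$, contrary to Lemma \ref{l:large}.

Thus $\Delta$ lies on a line $\linel_1$. The lines in the orbit $\linel_1^N$ are all fixed by $N_1$, and they are not concurrent. By Lemma \ref{l:large}, $N_1$ is not planar, so these lines form a triangle. This triangle is stabilized by $H_1$. Its vertices are fixed by $N_1$, so $\alpha$ is not one of them. A subgroup of index at most $2$ in $H_1$ now fixes three vertices and a fourth point, and this again contradicts Lemma \ref{l:large}.

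This completes the proof of Proposition \ref{p:abelian}.

\section{$G$ has more than one component}\label{s:components}

By Proposition \ref{p:abelian}, the components of $G$ are simple and their product has trivial centralizer. We show next that there is only one of them. We use an observation on which the arguments of \cite{cp} and \cite[Section 3]{gill} are based: if two groups commute, then a point-stabilizer in one fixes an orbit of the other point-wise.

\begin{proposition}\label{p:almostsimple}
Under the hypothesis, $G$ is almost simple.
\end{proposition}
\begin{proof}
Suppose that $G$ has $s\geq2$ components. Let $R$ be one of least order and put $C=C_G(R)$. Since $|G|$ is polynomially bounded, $|G:R\times C|\leq s|\Out R|\lesssim1$. So we may assume that $G=R\times C$. Then $|C|\geq|G|^{1/2}>v$, and $C_\alpha\neq1$ for every point $\alpha$.

Now $C_\alpha$ is normal in $G_\alpha$ and fixes $\alpha^R$ point-wise. By Lemma \ref{l:large}, no $R$-orbit contains a quadrangle and $R$ is not planar. Since $R$ has no orbit of length $3$, all of its orbits are collinear. By Lemma \ref{l:collinear} and (P4), $R$ consists of perspectivities with a common centre and a common axis $\linel$, and $G$ fixes $\linel$.

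Let $\alpha$ be a point moved by $R$. Then $\alpha^R$ consists of $|R|\leq x$ points of a line $\linel_1$, none of them on $\linel$. Thus $C_\alpha$ is nearly planar. It has index at most $|R|$ in $G_\alpha$, so $|R|>x^{1/6}$ by Lemma \ref{l:large}. The stabilizer in $C_\alpha$ of two points of $\linel\setminus\linel_1$ fixes a subplane of order at least $|R|$. By Lemma \ref{l:descent} it has order at most $x^2$. Hence $|G_\alpha|\leq x\cdot x^2\cdot x^2$, which contradicts Lemma \ref{l:large}.
\end{proof}

For the rest of the paper $L$ is the socle of $G$. Since $|G:L|\lesssim1$, we may assume that $G=L$.

\section{$L$ is alternating, sporadic or of small rank}\label{s:small}

\begin{proposition}\label{p:small}
Under the hypothesis, $L$ is of Lie type, and its type is not $A_1$, ${}^2A_2$, $B_2$, ${}^2B_2$, $G_2$, ${}^2G_2$, ${}^3D_4$ or ${}^2F_4$.
\end{proposition}
\begin{proof}
The sporadic groups are excluded because $|L|$ is large. If $L$ is alternating of degree $t$ then $t=O(\log x)$. The centralizer of a $3$-cycle has index at most $t^3$, so it satisfies the hypothesis. This contradicts Proposition \ref{p:abelian}.

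If $L$ has one of the listed types and $d$ is the least index of a proper subgroup, then $|L|=O(d^{10/3})$ by \cite[Table 4]{gmps}. Since $d\leq v$ we obtain $|L|=O(x^{20/3})$, a contradiction.
\end{proof}

\section{$L=PSL(3,q)$}\label{s:psl}

This is the case in which the Desarguesian planes arise. Much more is known about actions of $PSL(3,q)$ on planes \cite{bm}, but a count is enough here.

\begin{proposition}\label{p:psl}
Assume the hypothesis and let $L=PSL(3,q)$. Then $x=q$ and $\spaceP$ is Desarguesian.
\end{proposition}
\begin{proof}
We have $q^8>x^{15/2}$, so $q$ is large and $v<q^{11/5}$. The non-parabolic maximal subgroups of $L$ have order $O(q^4)$ \cite[Tables 8.3 and 8.4]{bhr}. So if $L$ moves $\alpha$, then $L_\alpha$ has index less than $q^{1/5}$ in a maximal parabolic subgroup $M$. The normal subgroup $q^2{:}SL(2,q)$ of $M$ has no proper subgroup of index less than $q$, and hence lies in $L_\alpha$. Thus $L_\alpha$ contains every transvection in $M$.

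It follows that a transvection fixes a proportion $(q+1)/(q^2+q+1)$ of each non-trivial orbit. By (P2),
$$x+\sqrt x+1>\frac{v}{q+1}=\frac{(x+\sqrt x+1)(x-\sqrt x+1)}{q+1},$$
so $x-\sqrt x<q$ and $v<2(q^2+q+1)$. There is therefore exactly one non-trivial orbit. It has length $q^2+q+1$, and $L$ is $2$-transitive on it. If $x>q$ then $L$ fixes at least $2x$ points, contrary to (P2). So $x=q$, and the theorem of Ostrom and Wagner \cite{ow} applies.
\end{proof}

\section{$L$ is one of the remaining groups of Lie type}\label{s:lie}

It remains to prove the following proposition. The superscripts $+$ and $-$ denote untwisted and twisted types.

\begin{proposition}\label{p:lie}
Under the hypothesis, $L$ is not of type $A_l^\pm$, $B_l$ or $C_l$ with $l\geq3$, nor of type $D_l^\pm$ with $l\geq4$, nor of type $F_4$, $E_6^\pm$, $E_7$ or $E_8$.
\end{proposition}

Suppose otherwise. Let $p$ be the characteristic and let $U$ be the Sylow $p$-subgroup given by the positive roots. Let $Z\leq Z(U)$ and $Z^-$ be the subgroups of order $q$ given by the highest and lowest roots, so that $S=\langle Z,Z^-\rangle\cong SL(2,q)$. The roots orthogonal to the highest root yield a subgroup $M$ which centralizes $S$ and contains an $L$-conjugate of $S$ \cite[\S\S2.6, 3.2]{gls}. Its type is as follows:
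\begin{center}
\begin{tabular}{c|c||c|c}
$L$ & $M$ & $L$ & $M$\\ \hline
$A_3^\pm,\ B_3,\ D_4^\pm$ & $A_1$ & $F_4$ & $C_3$\\
$A_l^\pm\ (l\geq4)$ & $A_{l-2}^\pm$ & $E_6^\pm$ & $A_5^\pm$\\
$B_l\ (l\geq4)$ & $B_{l-2}$ & $E_7$ & $D_6$\\
$C_l\ (l\geq3)$ & $C_{l-1}$ & $E_8$ & $E_7$\\
$D_l^\pm\ (l\geq5)$ & $D_{l-2}^\pm$ & &
\end{tabular}
\end{center}
Note that $\dim L\leq\frac{18}{5}\dim M$ unless $M$ has type $A_1$. We divide the argument according to the action of the non-trivial elements of $Z$.

\subsection{Case: $Z$ contains a non-trivial perspectivity}

Let $z\in Z$ be such a perspectivity and let $z^-\in Z^-$ be an $S$-conjugate of $z$. If $L$ fixes the centre of $z$ then every conjugate of $z$ has that centre, and $|L|\leq x$ by (P4). So $L$ does not fix the centre of $z$. Dually it does not fix the axis.

By Tits' Lemma \cite[1.6]{seitz}, a proper subgroup of $L$ containing $U$ lies in a proper standard parabolic subgroup. No such subgroup contains $z^-$, and so $L=\langle U,z^-\rangle$. Since $U$ fixes the centre and the axis of $z$, the element $z^-$ fixes neither. Symmetrically $z$ fixes neither the centre nor the axis of $z^-$.

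Thus $z$ and $z^-$ have distinct centres, and their only common fixed point is the intersection of their axes. But $M$ contains a conjugate of the pair $(z,z^-)$. The two distinct centres of this conjugate pair are both fixed by $S$. This is a contradiction.

\subsection{Case: some non-trivial element of $Z$ fixes a point}

By the previous case this element is not a perspectivity. Lemma \ref{l:sylow} and (L4) give $|L|\leq|U|^{5/2}\lesssim x^{15/2}$, contrary to the hypothesis.

\subsection{Case: $Z$ is semiregular on points}

Here $p$ divides $v$, so $p$ is odd. Neither $S$ nor $M$ fixes a point. The central involution $t$ of $S$ is centralized by $M$, so it is not a perspectivity. By (P3) it fixes a subplane $\spaceQ_1$ of order at most $x^{1/2}$, and $\spaceQ_1$ is stabilized by $S$ and $M$.

Suppose that $q=3$. Then $l$ is large, so $M$ is quasi-simple and $|L|\leq|M|^{3/2}$. The kernel of $M$ on $\spaceQ_1$ is central, of order $O(l)$. Now (\ref{e:rho}) gives $|M|\lesssim x^{4\rho}$ and $|L|\lesssim x^{6\rho}$, a contradiction.

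So $q>3$, and the simple group $S/\langle t\rangle$ acts faithfully on $\spaceQ_1$. An element of order $4$ in $S$ induces an involution on $\spaceQ_1$ which commutes with $M$, and which is therefore not a perspectivity. It fixes an $M$-invariant subplane $\spaceQ_2$ of order at most $x^{1/4}$.

If $M$ is not of type $A_1$ then (\ref{e:rho}) gives $|M|\lesssim x^{2\rho}$ as before. Hence $|L|\lesssim|M|^{18/5}\lesssim x^{36\rho/5}$, a contradiction.

If $M$ is of type $A_1$ then $M$ is a conjugate of $S$, so its point-stabilizers are $p'$-groups. By Dickson's list of the subgroups of $SL(2,q)$ \cite[\S6.5]{gls}, these have order $O(q)$. Counting the points in an $M$-orbit on $\spaceQ_2$, we find that $q^2=O(x^{1/2})$. Thus $|L|\leq q^{28}=O(x^7)$, which is our final contradiction.

This proves Proposition \ref{p:lie}. Propositions \ref{p:abelian} to \ref{p:lie} together give the Result of Section \ref{s:hypothesis}, and with it Theorem A.

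\end{document}
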